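# The stochastic Gross–Pitaevskii equation as a mean-field limit of open Bose gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the stochastic Gross–Pitaevskii equation with space-time white noise as the mean-field/large temperature limit of a Lindblad equation for bosons exchanging particles with a heat bath. The result covers the Wick-ordered cubic equation on the 2D torus, including the stochastic quantization equation of complex $\Phi^4_2$ theory, and the Hartree equation in dimensions up to three. The initial state may be out of equilibrium. Convergence is uniform in time, and holds in trace norm at positive times. The proof combines a Feynman–Kac bound on the Gibbs state with a compactness estimate for the quantum Dirichlet form.

**Contents.** 1. Introduction · 2. Main result · 3. The classical dynamics · 4. The quantum dynamics · 5. Equilibrium estimates · 6. Proof of the main theorem

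## 1. Introduction

The stochastic Gross–Pitaevskii (SGP) equation
$$
\partial_t u=-(\gamma+i\alpha)\big((1-\Delta)u+(w*|u|^2)u-\vartheta u\big)+\sqrt{2\gamma}\,\dot\beta \tag{1.1}
$$
is the Langevin dynamics associated with a nonlinear Gibbs measure. Here $\gamma>0$, $\alpha,\vartheta\in\mathbb R$, $w$ is an interaction potential and $\dot\beta$ is a complex space-time white noise. For $\alpha=1$ it is a standard model of a Bose gas close to condensation [18, 35]. For $\alpha=0$ it is the stochastic quantization equation of Parisi and Wu [31]. In dimensions $d\ge2$ its solutions are distributions and the nonlinearity must be renormalized. We refer to [9, 11, 12, 27, 36] for the Cauchy theory.

In the physics literature, (1.1) is obtained from a quantum master equation by a high temperature expansion and a truncation of the equation for the Wigner function [18]. To our knowledge, this passage from a quantum gas to a stochastic PDE has not been justified, in any dimension. The closest rigorous results concern

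- **(a)** the equilibrium measure, derived from bosonic Gibbs states in [15, 23, 24, 25] and, for local interactions in 2D and 3D, in [16, 26, 29];
- **(b)** the Hamiltonian flow $\gamma=0$, derived in 1D in [14] and recently, for Hartree interactions in 2D and 3D, in [30];
- **(c)** Lindblad equations with a fixed finite number of degrees of freedom, which are approximated by Fokker–Planck equations [17, 20], or in mean-field regimes with a deterministic limit [1, 2].

From a *classical* spin system, the real $\Phi^4_2$ dynamics was derived in [28].

In this paper we start from the Lindblad generators with exact detailed balance of [7, 13]. Generators of this type arise from weak system–bath couplings [33], and they have been studied for bosons with finitely many modes in [5, 6]. We prove that

- **(d)** the many-body dynamics converges to the Wick-ordered version of (1.1), with $w$ a delta function in 2D or a smooth function in dimension $d\le3$;
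- **(e)** this holds uniformly in time, for initial states of bounded relative entropy, and at positive times the solution of (1.1) determines the many-body state in trace norm;
- **(f)** the gas thermalizes in a time that stays bounded as the particle number diverges.

The main difficulty is that the jump operators are functions of the full interacting Hamiltonian, that their number diverges, and that the limiting drift is not square integrable in space for $d\ge2$. We use the Araki–Woods representation [4] to place all states in one gaussian $L^2$ space. There the quantum Dirichlet form controls an operator with compact resolvent, up to a weighted norm of the interaction force. We bound this norm by extending the Feynman–Kac comparison of interacting and free kernels of [19] and [24, Proposition 4.1] to renormalized interactions (see also [26]). To identify the limit we follow the scheme used in [30] for the Hamiltonian flow: domination by the Gibbs state, a superposition principle, and pathwise uniqueness.

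## 2. Main result

We work on $\mathbb T^d=(\mathbb R/\mathbb Z)^d$, with $e_k(x)=e^{ik\cdot x}$ for $k\in2\pi\mathbb Z^d$, and $h=1-\Delta$, $h_k=1+|k|^2$. The temperature is $T=\lambda^{-1}\to\infty$. On the bosonic Fock space over $L^2(\mathbb T^d)$, with number operator $N$, we set
$$
\mathsf a_k=\sqrt\lambda\,a(e_k),\qquad [\mathsf a_k,\mathsf a_l^*]=\lambda\delta_{kl},\qquad \theta_k=\lambda h_k,\qquad n_k=(e^{\theta_k}-1)^{-1}.
$$
The renormalized density has Fourier modes
$$
\mathsf D_p=\sum_k\big(\mathsf a_k^*\mathsf a_{k+p}-\lambda n_k\delta_{p,0}\big).
$$
These are commuting multiplication operators in position space.

Let $v$ be a real even Schwartz function with $\hat v\ge0$ and $g:=\hat v(0)>0$. The interaction $w$ has Fourier coefficients $\hat w(p)=\hat v(\varepsilon p)$. For $\vartheta\in\mathbb R$ and a commuting family $D=(D_p)$, put
$$
\mathcal W_\varepsilon[D]=\frac12\sum_p\hat w(p)|D_p|^2-(\vartheta+m_\varepsilon)D_0-E_\varepsilon .
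$$
We consider two cases. Below $h^{-1}(x)$ is the convolution kernel of $h^{-1}$.

- **(H)** *Hartree case:* $d\le3$, $\varepsilon=1$ and $m_\varepsilon=E_\varepsilon=0$.
- **(L)** *Local case:* $d=2$, $\varepsilon\to0$ with $\varepsilon\ge\lambda^\eta$, $\eta=10^{-5}$, and, as in [16], $m_\varepsilon=\int w(x)h^{-1}(x)\,dx$ and $E_\varepsilon=\frac12\int w(x)h^{-1}(x)^2dx$.

The Hamiltonian $H$ and the Gibbs state $\Gamma$ are given by
$$
K=\lambda H=K_0+\mathsf W,\qquad K_0=\lambda\, d\Gamma(h),\qquad \mathsf W=\mathcal W_\varepsilon[\mathsf D],\qquad \Gamma=Z^{-1}e^{-K}.
$$
Up to a constant, $H$ is the usual Hamiltonian $\sum_j-\Delta_j+\lambda\sum_{i<j}w(x_i-x_j)$ with a chemical potential. We write $\Gamma_0=Z_0^{-1}e^{-K_0}$ for the free state.

**The master equation.** For a function $f$, let $f(\mathrm{ad})B$ be the operator with matrix elements $f(E_i-E_j)B_{ij}$ in an eigenbasis of $K$. The bath is described by a smooth real function $\chi$ such that
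$$
\chi(\omega)=e^{-\omega/2}\chi(-\omega),\qquad \chi(0)=1,\qquad \chi'\text{ is Schwartz},\qquad \inf_{\omega\le0}\chi(\omega)>0 .
$$
An example is $\chi(\omega)=2/(1+e^{\omega/2})$. The bath adds and removes particles in all thermally populated modes,
$$
I=\{k:h_k\le\Lambda\},\qquad T(\log T)^2\le\Lambda\le T^{6/5}.
$$
For $B\in\mathcal B=\{\mathsf a_k,\mathsf a_k^*:k\in I\}$ we set, following [13],
$$
L_B=\chi(\mathrm{ad})B,\qquad R=\sum_{B\in\mathcal B}L_B^*L_B,\qquad Q=\tfrac i2\tanh(\mathrm{ad}/4)R .
$$
Given $\gamma>0$ and $\alpha\in\mathbb R$, the state evolves by
$$
\partial_t\sigma=-i\alpha[H,\sigma]+\frac{2\gamma}{\lambda^2}\Big(-i[Q,\sigma]+\sum_{B\in\mathcal B}L_B\sigma L_B^*-\frac12\{R,\sigma\}\Big). \tag{2.1}
$$
This defines a completely positive, trace-preserving semigroup $P_t$ that fixes $\Gamma$ (Lemma 4.1).

**The limiting equation.** Let $\mu_0$ be the complex gaussian measure with covariance $h^{-1}$. Let $u_k$ be the Fourier coefficients of the field and $D_p=\sum_k{:}\bar u_ku_{k+p}{:}$. We set
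$$
W=\mathcal W_1[D]\ \text{ in case (H)},\qquad W=\frac g2\int{:}|u|^4{:}-\vartheta\int{:}|u|^2{:}\ \text{ in case (L)},
$$
and $d\mu\propto e^{-W}d\mu_0$. The force $V_k=\partial W/\partial\bar u_k$ is the $k$-th Fourier coefficient of
$$
V(u)=(w*{:}|u|^2{:})u-\vartheta u\qquad\text{or}\qquad V(u)=g\,{:}|u|^2u{:}-\vartheta u,
$$
respectively. With $z=\gamma+i\alpha$ and $S_k=h_ku_k+V_k$, the SGP equation is
$$
u_k(t)=u_k(0)-z\int_0^tS_k(u(s))\,ds+\sqrt{2\gamma}\,\beta_k(t). \tag{2.2}
$$
The $\beta_k$ are independent complex Brownian motions with $\mathbb E|\beta_k(t)|^2=t$, independent of $u(0)$. Its solution for initial laws $\nu_0\ll\mu$ is constructed in Proposition 3.2.

For a finitely supported sequence $\xi$, let
$$
F_\xi=\exp i\sum_k(\bar\xi_ku_k+\xi_k\bar u_k),\qquad X_\xi=\exp i\sum_k(\bar\xi_k\mathsf a_k+\xi_k\mathsf a_k^*).
$$
A *trigonometric polynomial* is a finite sum $G=\sum c_jF_{\xi_j}$, and its Weyl quantization is $\mathrm{Op}(G)=\sum c_jX_{\xi_j}$. A family of states $\sigma_\lambda$ has the probability measure $\nu_0$ as *de Finetti measure* [3, 23] if $\mathrm{Tr}[X_\xi\sigma_\lambda]\to\int F_\xi\,d\nu_0$ for all $\xi$. Schatten norms are denoted $\|\cdot\|_p$.

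**Theorem 2.1 (Derivation of the stochastic Gross–Pitaevskii equation).**
*Assume (H) or (L). Let $\sigma_\lambda$ be states with de Finetti measure $\nu_0$ and*
$$
\limsup_{\lambda\to0}\mathrm{Tr}\big[\sigma_\lambda(\log\sigma_\lambda-\log\Gamma)\big]<\infty. \tag{2.3}
$$
*Then $\nu_0\ll\mu$. Let $u(t)$ solve (2.2) with initial law $\nu_0$, and let $f_t\,d\mu$ be the law of $u(t)$. For every real trigonometric polynomial $G$ and every $t_0>0$,*
$$
\lim_{\lambda\to0}\ \sup_{t\ge0}\Big|\mathrm{Tr}\big[\mathrm{Op}(G)P_t\sigma_\lambda\big]-\mathbb E\,G(u(t))\Big|=0, \tag{2.4}
$$
$$
\lim_{\lambda\to0}\ \sup_{t\ge t_0}\Big|\,\big\|P_t\sigma_\lambda-\Gamma^{1/2}\mathrm{Op}(G)\Gamma^{1/2}\big\|_1-\int|f_t-G|\,d\mu\,\Big|=0. \tag{2.5}
$$
*Moreover, in the joint limit,*
$$
\lim_{\lambda\to0,\ t\to\infty}\|P_t\sigma_\lambda-\Gamma\|_1=0. \tag{2.6}
$$

Since $G$ can be taken arbitrarily close to $f_t$, (2.5) approximates the full many-body state. The whole law of the process $u$ is also recovered.

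**Corollary 2.2 (Time-dependent correlations).**
*For $0<t_1<\dots<t_n$ and all $\xi_1,\dots,\xi_n$,*
$$
\mathrm{Tr}\Big[X_{\xi_n}P_{t_n-t_{n-1}}\big(\cdots X_{\xi_2}P_{t_2-t_1}(X_{\xi_1}P_{t_1}\sigma_\lambda)\big)\Big]\to\mathbb E\prod_{j=1}^nF_{\xi_j}(u(t_j)).
$$

**Remark 2.3 (Scope of the result).** The assumptions allow for a quench, in which $\sigma_\lambda$ is the Gibbs state at another value of $\vartheta$ (see Propositions 5.3 and 5.4). The particle number is of order $T\log T$ in 2D and $T^{3/2}$ in 3D. The limit does not depend on $\chi$ or $\Lambda$.

Our starting point is the Markovian equation (2.1), which we do not derive from a unitary evolution. We obtain no rate of convergence, and (2.6) is weaker than a uniform spectral gap. We have not tried to optimize $\eta$. The local 3D equation is not covered. ⋄

Constants $C$ never depend on $\lambda$, $\varepsilon$, $\Lambda$ or on Fourier indices, unless indicated, and $\lambda$ is assumed small.

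## 3. The classical dynamics

We use standard facts on Wiener chaos [22, 34]. On polynomials of bounded degree all $L^j(\mu_0)$ norms, $j<\infty$, are equivalent and the derivatives in $u_k,\bar u_k$ are continuous. Also, $e^{-W}\in L^j(\mu_0)$ for all $j<\infty$. Let $W_\varepsilon=\mathcal W_\varepsilon[D]$ and $V_{\varepsilon,k}=\partial W_\varepsilon/\partial\bar u_k$.

**Lemma 3.1 (Wick ordering in 2D).**
*With the counterterms of case (L), for all $0<\varepsilon\le1$,*
$$
\|W_\varepsilon-W\|_{L^2(\mu_0)}\le C\varepsilon^{1/4},\qquad \|V_{\varepsilon,k}\|_{L^2(\mu_0)}^2\le Ch_k^{-1/4}.
$$

*Proof.* By Wick's theorem,
$$
W_\varepsilon=\frac12\sum_p\hat w(p)\,{:}|D_p|^2{:}+\sum_k(\varrho_\varepsilon(k)-\vartheta)\,{:}|u_k|^2{:},\qquad \varrho_\varepsilon(k)=\int w(x)h^{-1}(x)(\cos k\cdot x-1)\,dx,
$$
where the quartic term is fully Wick ordered. We have $|\hat w(p)-g|\le C(\varepsilon|p|)^{1/2}$, $|\varrho_\varepsilon(k)|\le C\varepsilon^{1/4}|k|^{1/2}$ and $\sum_kh_k^{-1}h_{k+p}^{-1}\le Ch_p^{-7/8}$. Hence
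$$
\|W_\varepsilon-W\|^2\le C\varepsilon\sum_p|p|h_p^{-7/4}+C\varepsilon^{1/2}\sum_k|k|h_k^{-2},\qquad
\|V_{\varepsilon,k}\|^2\le C\sum_ph_p^{-7/8}h_{k-p}^{-1}+C\frac{1+|k|}{h_k},
$$
which gives both bounds. ∎

The generator of (2.2) acts as
$$
\mathcal LF_\xi=\Big(-2\gamma\sum_k|\xi_k|^2-2i\,\mathrm{Re}\sum_k\bar\xi_k\,zS_k\Big)F_\xi. \tag{3.1}
$$
We call a solution of (2.2) *dominated* if the law of $u(t)$ is at most $M\mu$ for some $M$ and all $t$. Well-posedness of the SGP equation is known [9, 27, 36], but we need it in the following form.

**Proposition 3.2 (Uniqueness for the Fokker–Planck equation).**
*There is a measurable map $\Theta$ such that, for every initial law $\nu_0\ll\mu$, the process $u=\Theta(u(0),\beta)$ is a Markov solution of (2.2). It leaves $\mu$ invariant, and every dominated solution is of this form. If $\nu_t\le M\mu$ is a weakly continuous curve of probability measures with*
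$$
\int F_\xi\,d\nu_t=\int F_\xi\,d\nu_0+\int_0^t\!\!\int\mathcal LF_\xi\,d\nu_s\,ds\qquad\text{for all }\xi,t, \tag{3.2}
$$
*then $\nu_t$ is the law of $u(t)$.*

*Proof.* **Step 1: pathwise uniqueness.** Let $(a,b)=(3/4,1)$ in case (H) and $(a,b)=(1/4,3/2)$ in case (L). If $u$ and $u+r$ have laws $\ll\mu_0$ and $r\in H^b$, then almost surely
$$
\|V(u+r)-V(u)\|_{H^{-a}}\le A(u)(1+\|r\|_{H^b})^2\|r\|_{H^b}, \tag{3.3}
$$
where $A(u)$ and $\|V(u)\|_{H^{-a}}$ have moments of all orders under $\mu_0$. Indeed, the difference equals
$$
\big(w*(2\,\mathrm{Re}\,\bar ur+|r|^2)\big)(u+r)+(w*{:}|u|^2{:}-\vartheta)r
$$
in case (H), and
$$
g\big(2\,{:}|u|^2{:}\,r+{:}u^2{:}\,\bar r+2u|r|^2+\bar ur^2+|r|^2r\big)-\vartheta r
$$
in case (L). These identities hold for Fourier truncations and pass to the limit in probability. In the first case $w$ is smooth and $u\in H^{-3/4}$. In the second, the Wick powers belong to $H^{-1/4}$, on which $H^{3/2}$ acts by multiplication.

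Let $u$ and $u+r$ be dominated solutions with the same data and noise. Then
$$
r(t)=-z\int_0^te^{-z(t-s)h}\big(V(u+r)-V(u)\big)(s)\,ds,\qquad \|e^{-zth}\|_{H^{-a}\to H^b}\le Ct^{-7/8}.
$$
By domination, $A(u)$, $\|V(u)\|_{H^{-a}}$ and $\|V(u+r)\|_{H^{-a}}$ are almost surely locally $L^{16}$ in time. So $r$ is locally bounded in $H^b$. By (3.3) and Hölder's inequality,
$$
\|r(t)\|_{H^b}^{16}\le C\int_0^tA(u(s))^{16}\|r(s)\|_{H^b}^{16}\,ds
$$
on bounded intervals, with a random constant. Hence $r=0$.

**Step 2: superposition.** We use [37, Theorem 2.5]: a weakly continuous curve of probability measures on $\mathbb R^n$ solving a Fokker–Planck equation, with coefficients integrable for $dt\otimes\nu_t$, consists of the marginals of a solution of the associated martingale problem.

Let $\nu_t$ satisfy (3.2). By Fourier inversion, its projection on the modes $h_k\le n$ solves such an equation. The drift is the conditional expectation of $-zS_k$ given $t$ and these modes. Let $u^n$ be the corresponding process and $\beta^n$ its driving Brownian motion.

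For each $k$ the drift is bounded in $L^2$, uniformly in $n$. So $(u^n,\beta^n)$ is tight, coordinate by coordinate, and any limit $(u,\beta)$ has marginals $\nu_t$. Let $G$ be a bounded continuous function of finitely many modes. For large $n$, replacing the $k$-th drift by $-zG(u^n)$ on $[0,t]$ costs at most $|z|Mt\|S_k-G\|_{L^1(\mu)}$ in expectation. The same bound holds for replacing $S_k(u)$ by $G(u)$. Letting $n\to\infty$ and then $G\to S_k$, we find that $u$ solves (2.2).

**Step 3: conclusion.** Gaussian integration by parts gives $\int\mathcal LF_\xi\,d\mu=0$, so Step 2 provides a stationary solution. Two copies of it that are conditionally independent given $(u(0),\beta)$ agree by Step 1. It is thus of the form $\Theta(u(0),\beta)$. If $\nu_0\le M\mu$, then $\Theta$ produces a dominated solution, which by Step 1 is the one of Step 2. Finally, uniqueness on $[0,s]$ shows that $u|_{[0,s]}$ depends only on $u(0)$ and $\beta|_{[0,s]}$. Uniqueness on $[s,\infty)$ then gives the Markov property. ∎

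## 4. The quantum dynamics

We write $\langle B\rangle=\mathrm{Tr}[B\Gamma]$, $\langle B\rangle_0=\mathrm{Tr}[B\Gamma_0]$ and $\tau_sB=e^{isK}Be^{-isK}$. The norm
$$
\|B\|_\Gamma=\|B\Gamma^{1/4}\|_4+\|\Gamma^{1/4}B\|_4
$$
is invariant under $\tau_s$ and under adjoints. Hölder's inequality gives
$$
\|\Gamma^{1/4}B_1B_2\Gamma^{1/4}\|_2\le\|B_1\|_\Gamma\|B_2\|_\Gamma,\qquad \|B\Gamma^{1/4}\|_4^2=\|\Gamma^{1/4}B^*B\Gamma^{1/4}\|_2\le\langle(B^*B)^2\rangle^{1/2}. \tag{4.1}
$$
A state $\sigma\le M\Gamma$ can be written $\sigma=\Gamma^{1/4}Y\Gamma^{1/4}$, with $Y=\Gamma^{1/4}X\Gamma^{1/4}$ and $0\le X\le M$. We call such a $Y$ *$M$-dominated* and regard it as a vector in the Hilbert–Schmidt class $\mathfrak S^2$. For any bounded $X$ and $Y=\Gamma^{1/4}X\Gamma^{1/4}$,
$$
\|BY\|_2+\|YB\|_2\le\|X\|\,\|B\|_\Gamma. \tag{4.2}
$$

The quantum force is
$$
\mathsf V_k:=\lambda^{-1}[\mathsf a_k,\mathsf W]=\sum_p\hat w(p)\mathsf D_p\mathsf a_{k-p}+\big(\tfrac\lambda2w(0)-\vartheta-m_\varepsilon\big)\mathsf a_k,\qquad \mathsf S_k:=\lambda^{-1}[\mathsf a_k,K]=h_k\mathsf a_k+\mathsf V_k. \tag{4.3}
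$$
The absolute values of the coefficients in $\mathsf V_k$ sum to at most $C\varepsilon^{-2}$.

The function $q(\omega)=e^{\omega/4}\chi(\omega)$ is even and Schwartz. Put $A_B=q(\mathrm{ad})B$ and $L_B'=\chi(-\mathrm{ad})B=(L_{B^*})^*$. Then
$$
L_B\Gamma^{1/4}=\Gamma^{1/4}A_B,\qquad \Gamma^{1/4}L'_B=A_B\Gamma^{1/4}. \tag{4.4}
$$
Let $\kappa(s)=2/\cosh(2\pi s)$, the probability density with Fourier transform $\mathrm{sech}(\omega/4)$. We define
$$
\partial_{B,s}Y=\lambda^{-1}\big(\tau_s(L_B)Y-Y\tau_s(L'_B)\big),\qquad \mathcal E(Y,Y')=\sum_{B\in\mathcal B}\int\kappa(s)\langle\partial_{B,s}Y,\partial_{B,s}Y'\rangle\,ds,
$$
and $\mathcal E(Y)=\mathcal E(Y,Y)$. This way of writing the Dirichlet form is known [5, 8, 32]. We include a proof for our unbounded setting.

**Lemma 4.1 (The semigroup and its Dirichlet form).**
*Let $\Pi_n=\mathbb 1(N\le n)$ and replace each $B\in\mathcal B$ by $\Pi_nB\Pi_n$ in (2.1). The resulting semigroups converge strongly on the trace class, as $n\to\infty$, to a completely positive, trace-preserving semigroup $P_t$ with $P_t\Gamma=\Gamma$.*

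*If $\sigma\le M\Gamma$, then $P_t\sigma=\Gamma^{1/4}Y(t)\Gamma^{1/4}$, where $Y(t)$ is $M$-dominated and evolves by a contraction semigroup on $\mathfrak S^2$. For $\Phi=\Gamma^{1/4}X_\xi\Gamma^{1/4}$,*
$$
2\gamma\int_0^\infty\mathcal E(Y(t))\,dt\le M^2,\qquad \frac d{dt}\langle Y(t),\Phi\rangle=\frac{i\alpha}\lambda\langle Y(t),[K,\Phi]\rangle-\gamma\,\mathcal E(Y(t),\Phi). \tag{4.5}
$$

*Proof.* Here $\lambda$ is fixed.

**Step 1: boundedness.** If $f'(\omega)=\int e^{is\omega}j(s)\,ds$ with $j$ Schwartz, then
$$
f(\mathrm{ad})B=f(0)B+\int(\tau_sB-B)\frac{j(s)}{is}\,ds.
$$
So $f(\mathrm{ad})$ preserves the class of bounded $B$ for which $s\mapsto\tau_sB$ is Hölder continuous in norm, with an arbitrarily small loss in the exponent. By (4.3), $\Pi_nB\Pi_n$ is in this class for $B\in\mathcal B$. Thus $L_B$, $R$ and $Q$ are bounded on $\{N\le n\}$ by a power of $n$. The truncated equation is a bounded Lindblad perturbation of a unitary evolution.

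**Step 2: the form.** We have $R/2+iQ=\frac12e^{-\mathrm{ad}/4}\mathrm{sech}(\mathrm{ad}/4)R$. With (4.4), equation (2.1) becomes
$$
\partial_tY=-\mathcal AY,\qquad \mathcal A=\frac{i\alpha}\lambda[K,\cdot\,]+\frac{2\gamma}{\lambda^2}\mathcal G,\qquad \mathcal GY=\tfrac12\{\mathrm{sech}(\mathrm{ad}/4)R,Y\}-\sum_BA_BYA_B^*.
$$
We claim that $\lambda^2\mathcal E(Y)=2\langle Y,\mathcal GY\rangle$. It suffices to take $Y$ with finitely many nonzero matrix elements in the eigenbasis of $K$.

Expand the square in $\mathcal E$. The two diagonal terms give $\langle Y,\{\mathrm{sech}(\mathrm{ad}/4)R,Y\}\rangle$. Decomposing $B=\sum_\omega B_\omega$ with $[K,B_\omega]=\omega B_\omega$, the cross term is
$$
-2\,\mathrm{Re}\sum_{B,\omega,\omega'}q(\omega)q(\omega')\frac{e^{(\omega'-\omega)/4}}{\cosh((\omega'-\omega)/4)}\mathrm{Tr}\big[Y^*(B_\omega)^*YB_{\omega'}\big].
$$
Complex conjugation of the trace amounts to $(B,\omega,\omega')\mapsto(B^*,-\omega,-\omega')$. Taking the real part therefore replaces the fraction by $1$, and the claim follows. It holds for the truncated generators too. By (4.4), $\partial_{B,s}\Gamma^{1/2}=0$, so the truncated semigroups fix $\Gamma$.

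**Step 3: removing the truncation.** The operator $\mathcal A$ is accretive on the set $\mathcal D$ of all $Y\in D(\alpha[K,\cdot\,])$ with $Y=\Pi_nY\Pi_n$ for some $n$. Split $Y$ into blocks between the $i$- and $j$-particle sectors. Only $\sum A_BYA_B^*$ couples different blocks. It connects $(i,j)$ to $(i\pm1,j\pm1)$, with norm at most $C_\lambda(i+j+1)$.

If $Y\perp(1+\mathcal A)\mathcal D$, then $Y$ solves the adjoint equation block by block. Testing it with $\zeta_n^2Y$, where $\zeta_n=(1-(i+j)/n)_+$, the IMS formula gives $\|\zeta_nY\|_2^2\le C_\lambda n^{-1}\|Y\|_2^2$. Thus $Y=0$, and $\mathcal D$ is a core for the generator of a contraction semigroup.

By the Trotter–Kato theorem the truncated semigroups converge strongly on $\mathfrak S^2$. They converge on the trace class because $\Gamma^{1/4}\mathfrak S^2\Gamma^{1/4}$ is dense in it. Domination is preserved by positivity. Finally, (4.5) holds for the truncated dynamics and passes to the limit, since by (4.2) all powers of $N$ are uniformly bounded on $M$-dominated vectors and on $\Phi$. ∎

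## 5. Equilibrium estimates

### 5.1. A fixed Hilbert space

Let $s_k=h_k^{-1/2}$, $s_k^-=\sqrt{\lambda n_k}$ and $s_k^+=\sqrt{\lambda(n_k+1)}$. Then $s_k^-\le s_k\le s_k^+$ and $|s_k^\pm-s_k|\le\sqrt\lambda$. On $\mathfrak S^2$ we define
$$
\lambda\,b_kY=s_k^+\mathsf a_kY-s_k^-Y\mathsf a_k,\qquad \lambda\,c_kY=s_k^+Y\mathsf a_k^*-s_k^-\mathsf a_k^*Y. \tag{5.1}
$$
These are two commuting families of annihilation operators with cyclic vacuum $\Gamma_0^{1/2}$ [4]. The Wiener–Itô isomorphism thus identifies $\mathfrak S^2$ with $L^2(\mu_0)$, so that $\Gamma_0^{1/2}=1$ and $u_k=s_k(b_k+c_k^*)$. We use this identification from now on.

The operators $b_k,c_k$ and $\mathcal N=\sum_k(b_k^*b_k+c_k^*c_k)$ on $L^2(\mu_0)$ do not depend on $\lambda$. Operators on Fock space act by left multiplication unless otherwise stated, and
$$
\mathsf a_k=s_k^+b_k+s_k^-c_k^*,\qquad [K_0,\cdot\,]=\sum_k\theta_k(b_k^*b_k-c_k^*c_k).
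$$
The map $Y\mapsto Y^*$ is complex conjugation, so all estimates below also hold for right multiplication.

We write $B=O_j(x)$ if $B$ changes $\mathcal N$ by at most $2j$ and $\|B(\mathcal N+1)^{-j}\|\le Cx$. A polynomial of degree at most $2j$ is $O_j$ of its $L^2$ norm. We shall need the truncated classical objects
$$
D'_p=\sum_{h_k,\,h_{k+p}\le\lambda^{-1/2}}{:}\bar u_ku_{k+p}{:},\qquad W'=\mathcal W_\varepsilon[D'].
$$

**Lemma 5.1 (Comparison with the classical field).**
*Uniformly in $k$ and $p$, the differences $\mathsf a_k-u_k$, $\mathsf D_p-D_p$ and $D'_p-D_p$ are $O_1(\lambda^{1/16})$. Consequently $\mathsf W-W_\varepsilon$ and $W'-W_\varepsilon$ are $O_2(\varepsilon^{-2}\lambda^{1/16})$. For all $j\ge0$,*
$$
\langle e^{-j\mathsf W}\rangle_0+\int e^{-jW'}d\mu_0\le C_j. \tag{5.2}
$$

*Proof.* The claim for $\mathsf a_k$ is clear. With $l=k+p$,
$$
\mathsf D_p=\sum_k\big(s_k^+s_l^+b_k^*b_l+s_k^-s_l^-c_l^*c_k+s_k^+s_l^-b_k^*c_l^*+s_k^-s_l^+c_kb_l\big),
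$$
and $D_p$ is obtained by replacing $s^\pm$ with $s$. The first two terms are $O_1$ of the supremum of their coefficients. The last two are $O_1$ of the $\ell^2$ norm of their coefficients.

For $\mathsf D_p-D_p$, the supremum is at most $C\sqrt\lambda$, and the squared $\ell^2$ norm is at most
$$
C\lambda^2\sum_ln_l+C\sum_ks_k^2\min(\lambda,s_{k\pm p}^2)\le C\lambda^{1/4},
$$
by Cauchy–Schwarz and $\sum s_k^4<\infty$. For $D'_p-D_p$ the corresponding bounds are $\lambda^{1/4}$ and $C\lambda^{1/8}$.

In case (H), (5.2) holds because $\mathcal W_\varepsilon$ is bounded below. In case (L) we use Nelson's argument [34]. Let $\tilde D$ be $\mathsf D$ or $D'$. The operators $\mathcal W_{\varepsilon'}[\tilde D]$, $\varepsilon\le\varepsilon'\le1$, commute, so they have a joint distribution in the vector $1$. Completing the square in $\tilde D_0$ gives
$$
\mathcal W_{\varepsilon'}[\tilde D]\ge-C(1+|\log\varepsilon'|)^2.
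$$
By Lemma 3.1 and the above, $U=\mathcal W_\varepsilon[\tilde D]-\mathcal W_{\varepsilon'}[\tilde D]$ is $O_2(\varepsilon'^{1/4})$. Hence $\|U^n1\|\le(Cn^2\varepsilon'^{1/4})^n$. Taking $n$ to be a small multiple of $\varepsilon'^{-1/8}$, we obtain
$$
\mathbb P\big(\mathcal W_\varepsilon[\tilde D]<-1-C(1+|\log\varepsilon'|)^2\big)\le C\exp(-\varepsilon'^{-1/8}/C).
$$
For $\varepsilon'<\varepsilon$ the left side vanishes. This tail bound implies (5.2). ∎

### 5.2. Kernel bound and convergence of the Gibbs state

**Lemma 5.2 (Domination by the free state).**
*We have $C^{-1}\le Z/Z_0\le\langle e^{-\mathsf W}\rangle_0$. Let $B$ and $B_+$ be operators, polynomially bounded in $N$, such that $|B\Psi|\le B_+|\Psi|$ pointwise in position space for all $\Psi$. Then*
$$
|\langle B\rangle|\le C\,\langle B_+^*B_++B_+B_+^*\rangle_0^{1/2}.
$$

*Proof.* In the Feynman–Kac formula for $e^{-K}$, a path $x_s$ carries the weight $\exp(-\int_0^1\mathsf W(x_s)\,ds)$. By Jensen's inequality this is at most $\int_0^1e^{-\mathsf W(x_s)}ds$. In each particle sector we thus have the kernel estimate
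$$
0\le e^{-K}(x;y)\le\int_0^1\big(e^{-(1-s)K_0}e^{-\mathsf W}e^{-sK_0}\big)(x;y)\,ds,
$$
which is preserved by bosonic symmetrization. It follows that
$$
\frac Z{Z_0}|\langle B\rangle|\le\int_0^1\mathrm{Tr}\big[B_+\Gamma_0^{1-s}e^{-\mathsf W}\Gamma_0^s\big]ds\le\langle B_+^*B_++B_+B_+^*\rangle_0^{1/2}\langle e^{-2\mathsf W}\rangle_0^{1/2}.
$$
The last step is Cauchy–Schwarz in an eigenbasis of $\Gamma_0$, with $\int_0^1x^{1-s}y^sds\le(x+y)/2$. For $B=B_+=1$, the first inequality gives the upper bound on $Z/Z_0$. The Peierls–Bogoliubov inequality gives $Z/Z_0\ge e^{-\langle\mathsf W\rangle_0}\ge C^{-1}$. We conclude with (5.2). ∎

Let $\varphi=(d\mu/d\mu_0)^{1/2}$, $\mathfrak z=\int e^{-W'}d\mu_0$ and $\varphi'=\mathfrak z^{-1/2}e^{-W'/2}$. By Lemmas 3.1 and 5.1, $\varphi'\to\varphi$ in $L^2(\mu_0)$. The next statement is a form of the equilibrium limit [15, 16, 25] suited to our purpose.

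**Proposition 5.3 (Convergence of the Gibbs state).**
*We have $\|\Gamma^{1/2}-\varphi'\|\le C\lambda^{1/64}$. In particular $\Gamma^{1/2}\to\varphi$ in $L^2(\mu_0)$.*

*Proof.* For $0\le s\le1$, the function $\mathcal N^je^{-sW'}$ is $e^{-sW'}$ times a polynomial of bounded degree and bounded $L^2$ norm. This follows by induction from the chain rule for the Ornstein–Uhlenbeck operator $\mathcal N$. With (5.2) we obtain
$$
\|\mathcal N^je^{-sW'}\|\le C_j. \tag{5.3}
$$
Differentiating $\langle e^{-s\mathsf W}1,e^{-(1-s)W'}\rangle$ in $s$ and using Lemma 5.1, we find $|\langle e^{-\mathsf W}\rangle_0-\mathfrak z|\le C\lambda^{1/32}$. Hence $Z/Z_0\le\mathfrak z+C\lambda^{1/32}$.

For $0\le s\le1/2$, let $\Omega(s)=Z_0^{-1/2}e^{-sK}e^{-(1/2-s)K_0}$. By Hölder's inequality, $\|\Omega(s)\|_2\le(Z/Z_0)^s\le C$. Moreover $\Omega(0)=1$ and $\partial_s\Omega=-[K_0,\Omega]-\mathsf W\Omega$. On functions of the modes $h_k\le\lambda^{-1/2}$, the operator $[K_0,\cdot\,]$ is bounded by $\lambda^{1/2}\mathcal N$. Therefore
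$$
\Big|\frac d{ds}\langle\Omega(s),e^{-(1-s)W'}\rangle\Big|=\big|\big\langle\Omega(s),([K_0,\cdot\,]+\mathsf W-W')e^{-(1-s)W'}\big\rangle\big|\le C\lambda^{1/32}.
$$
So $\langle\Omega(1/2),e^{-W'/2}\rangle=\mathfrak z+O(\lambda^{1/32})$. Since $\|\Omega(1/2)\|_2^2=Z/Z_0$, we get $\|\Omega(1/2)-e^{-W'/2}\|^2\le C\lambda^{1/32}$. It remains to normalize. ∎

### 5.3. Bounds on the force

A *monomial* is a product of factors $\mathsf a_k$, $\mathsf a_k^*$, $\mathsf D_p$. Its *symbol* is the same product of $u_k$, $\bar u_k$, $D_p$. We fix $\delta=1/36$.

**Proposition 5.4 (Moments and force).**
*For a monomial $B$ with symbol $B^{\rm cl}$,*
$$
|\langle B\rangle|\le C,\qquad \Big|\langle B\rangle-\int B^{\rm cl}\varphi'^2d\mu_0\Big|\le C\lambda^{1/64}, \tag{5.4}
$$
*where $C$ depends only on the number of factors. Furthermore,*
$$
\sum_{k\in I}h_k^\delta(h_k^{-1}+\lambda)\|\mathsf V_k\|_\Gamma^2\le C. \tag{5.5}
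$$

*Proof.* **Step 1: monomials.** In the pointwise sense of Lemma 5.2, $\mathsf a_k$, $\mathsf a_k^*$ and $\mathsf D_p$ are dominated by $\mathsf a_0$, $\mathsf a_0^*$ and $1+|\mathsf D_p|^2$. Free expectations of monomials are bounded by Lemma 5.1. This proves the first bound in (5.4). For the second we write
$$
|\langle B\rangle-\langle\varphi',B\varphi'\rangle|\le\|\Gamma^{1/2}-\varphi'\|\big(\langle B^*B\rangle^{1/2}+\|B^*\varphi'\|\big),
$$
and use Proposition 5.3, Lemma 5.1 and (5.3).

**Step 2: summability in momentum.** Let $\mathcal T_y$ be the second quantization $d\Gamma$ of the translation by $y$. By Parseval's identity,
$$
\sum_l(\mathsf a_l^*\mathsf a_l)^2=\lambda^2\int\mathcal T_y\mathcal T_{-y}\,dy,
$$
so this operator preserves positivity. Occupation numbers are geometric in the free state. By Minkowski's inequality, the square root of its free second moment is at most $C\lambda^2\sum_l(n_l^2+n_l^{1/2})\le C$. Set $y_l=\langle(\mathsf a_l^*\mathsf a_l+\lambda)^2\rangle^{1/2}$. Lemma 5.2 and $|I|\le C\lambda^{-9/5}$ give
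$$
\sup_p\sum_{k\in I}y_{k-p}^2\le C.
$$

For $x>0$ we have $|\mathsf D_p|^2\le x+x^{-j}|\mathsf D_p|^{2j+2}$. With (4.1) and (5.4), this gives, for $\mathsf a_l^\sharp\in\{\mathsf a_l,\mathsf a_l^*\}$,
$$
\|\mathsf D_p\mathsf a_l^\sharp\Gamma^{1/4}\|_4^2\le x\,y_l+C_jx^{-j}.
$$
We take $x=h_k^\delta$ and $j=3/\delta$. We apply this to (4.3) and to its adjoint, which has the same form after commuting $\mathsf D_{-p}$ to the left. The result is
$$
\|\mathsf V_k\|_\Gamma^2\le C\varepsilon^{-4}\sum_p\pi_p\big(h_k^\delta y_{k-p}+h_k^{-3}\big)
$$
for a probability vector $\pi$ independent of $k$. Since $\sum_{k\in I}h_k^{6\delta}(h_k^{-1}+\lambda)^2\le C+C\lambda^2\Lambda^{5/3}\le C$, Cauchy–Schwarz yields
$$
\sum_{k\in I}h_k^{2\delta}(h_k^{-1}+\lambda)\|\mathsf V_k\|_\Gamma^2\le C\varepsilon^{-4}.
$$
This proves (5.5) in case (H). In case (L) it bounds the contribution of the modes $h_k\ge\varepsilon^{-4/\delta}$.

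**Step 3: low modes in case (L).** There remain at most $C\varepsilon^{-144}$ modes, all with $h_k\le\lambda^{-1}$. By (4.1), (5.4), (5.2) and Lemma 3.1,
$$
\|\mathsf V_k\|_\Gamma^4\le C\int|V_{\varepsilon,k}|^4\varphi'^2d\mu_0+C\varepsilon^{-8}\lambda^{1/64}\le Ch_k^{-1/2}+C\varepsilon^{-8}\lambda^{1/64}.
$$
They contribute at most $C\sum_kh_k^{\delta-5/4}+C\varepsilon^{-148}\lambda^{1/128}\le C$. ∎

## 6. Proof of the main theorem

We first collect some facts on Weyl operators. Polynomials are a core for multiplication by $\sum(\bar\xi_ku_k+\xi_k\bar u_k)$. So Lemma 5.1 implies that left and right multiplication by $X_\xi$ converge strongly to multiplication by $F_\xi$.

In the eigenbasis of $K$, the inequality $|e^{-\omega/4}-1|\le|e^{-\omega/2}-1|$ gives
$$
\|\Gamma^{1/4}X_\xi\Gamma^{1/4}-X_\xi\Gamma^{1/2}\|_2\le\|[X_\xi,\Gamma^{1/2}]\|_2 .
$$
By Proposition 5.3, therefore,
$$
[X_\xi,\Gamma^{1/2}]\to0,\qquad \Phi_\xi:=\Gamma^{1/4}X_\xi\Gamma^{1/4}\to F_\xi\varphi\qquad\text{in }L^2(\mu_0). \tag{6.1}
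$$
The vectors $F_\xi\varphi$ span a dense subspace.

By the Weyl relations, $\mathrm{Op}(G_1)\mathrm{Op}(G_2)=\mathrm{Op}(G_1G_2)+O(\lambda)$ in norm. By comparison with anti-Wick quantization, $\|\mathrm{Op}(G)\|\le\sup|G|+O(\lambda)$. For any finite measure, a measurable function bounded by $1$ is an almost everywhere limit of trigonometric polynomials bounded by $1$. These facts have the following consequence.

**Lemma 6.1 (From $L^2$ to the trace class).**
*A weak limit of $M$-dominated vectors has the form $f\varphi$ with $0\le f\le M$. If $Y_\lambda=Y_\lambda^*\to f\varphi$ strongly, then $\|\Gamma^{1/4}Y_\lambda\Gamma^{1/4}\|_1\to\int|f|\,d\mu$.*

*Proof.* For the first claim, pass to the limit in $0\le\mathrm{Tr}[\mathrm{Op}(G)^*\mathrm{Op}(G)\sigma]\le M\langle\mathrm{Op}(G)^*\mathrm{Op}(G)\rangle$.

For the second, the lower bound follows by testing with $\mathrm{Op}(G)$, $|G|\le1$. For the upper bound, choose $G_\pm$ with $|G_\pm|^2$ close to $f_\pm$ in $L^2(\mu)$. Let $X_\pm=\mathrm{Op}(G_\pm)^*\mathrm{Op}(G_\pm)\ge0$. Then
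$$
\|\Gamma^{1/4}Y_\lambda\Gamma^{1/4}\|_1\le\langle X_++X_-\rangle+\|Y_\lambda-\Gamma^{1/4}(X_+-X_-)\Gamma^{1/4}\|_2,
$$
and we use (6.1). ∎

### 6.1. Compactness

The operator $\mathcal M=\sum_kh_k^\delta(b_k^*b_k+c_k^*c_k)$ is independent of $\lambda$ and has compact resolvent.

**Proposition 6.2 (Compactness from the Dirichlet form).**
*For every $M$-dominated $Y$ and $n\ge1$,*
$$
\|\mathbb 1(\mathcal M>n)Y\|^2\le\frac Cn\big(\mathcal E(Y)+M^2\big)+o(1)M^2,
$$
*where $o(1)\to0$ as $\lambda\to0$, uniformly in $Y$ and $n$.*

*Proof.* By (4.3), $(\mathrm{ad}+\theta_k)\mathsf a_k=-\lambda\mathsf V_k$. This gives Duhamel's formula
$$
\tau_s\mathsf a_k=e^{-is\theta_k}\mathsf a_k-i\lambda\int_0^se^{-i(s-r)\theta_k}\tau_r\mathsf V_k\,dr \tag{6.2}
$$
and the identity
$$
\big(\chi(\pm\mathrm{ad})-\chi(\mp\theta_k)\big)\mathsf a_k=\mp\lambda\int_0^1\chi'\big(\pm r\,\mathrm{ad}\mp(1-r)\theta_k\big)\mathsf V_k\,dr.
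$$
Since $\chi'$ is the Fourier transform of an integrable function, the last integral is an integral of $\tau_s\mathsf V_k$ against a measure of bounded mass. As $\chi$ is bounded, we obtain
$$
\big\|\tau_s\chi(\pm\mathrm{ad})\mathsf a_k-e^{-is\theta_k}\chi(\mp\theta_k)\mathsf a_k\big\|_\Gamma\le C\lambda(1+|s|)\|\mathsf V_k\|_\Gamma.
$$
Now $\chi(\theta_k)/\chi(-\theta_k)=s_k^-/s_k^+$. With (5.1) and (4.2) we find
$$
\big\|\partial_{\mathsf a_k,s}Y-e^{-is\theta_k}\sqrt{\gamma_k}\,b_kY\big\|\le CM(1+|s|)\|\mathsf V_k\|_\Gamma,\qquad \gamma_k=\chi(-\theta_k)^2\,\frac{1-e^{-\theta_k}}\lambda.
$$
The same bound holds for $\partial_{\mathsf a_k^*,s}Y+e^{is\theta_k}\sqrt{\gamma_k}\,c_kY$. Our assumptions on $\chi$ give $\gamma_k^{-1}\le C(h_k^{-1}+\lambda)$, so $h_k^\delta/\gamma_k\le C$ on $I$. We square, integrate against $\kappa$, and sum with weights $h_k^\delta/\gamma_k$. By (5.5),
$$
\sum_{k\in I}h_k^\delta\big(\|b_kY\|^2+\|c_kY\|^2\big)\le C\big(\mathcal E(Y)+M^2\big).
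$$

Let $\Pi'$ be the projection on vectors with no $b$ or $c$ quanta outside $I$. It commutes with $\mathcal M$, and it remains to show that $\|(1-\Pi')Y\|=o(1)M$. Let $\Pi$ be the projection of Fock space on states with no particle outside $I$.

Both $\Pi'$ and $Y\mapsto\Pi Y\Pi$ act as the identity on the modes in $I$ and as a rank-one projection on the other modes. The two unit vectors involved have overlap $\prod_{k\notin I}(1-e^{-\theta_k})^{1/2}$. This tends to $1$ because $\Lambda\ge T(\log T)^2$. So the two projections differ by $o(1)$ in norm.

Since $\Pi'\to1$ strongly and $\Gamma^{1/2}\to\varphi$, we deduce that $\langle1-\Pi\rangle\to0$. By (4.1) and (4.2), $\|Y-\Pi Y\Pi\|_2\le2M\langle1-\Pi\rangle^{1/4}$, which concludes the proof. ∎

### 6.2. Convergence of the generator

**Proposition 6.3 (Action on Weyl operators).**
*Fix $\xi$ and write $\Phi=\Phi_\xi$, $F=F_\xi$. Then*
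$$
\sum_{k\in I}\int\kappa(s)\Big(\|\partial_{\mathsf a_k,s}\Phi-i\xi_k\Phi\|^2+\|\partial_{\mathsf a_k^*,s}\Phi+i\bar\xi_k\Phi\|^2\Big)ds\to0. \tag{6.3}
$$
*For each fixed $k$, weakly in $L^2(\mu_0)$,*
$$
\int\kappa(s)\,\partial_{\mathsf a_k,s}^*\Phi\,ds\rightharpoonup(\bar S_k-i\bar\xi_k)F\varphi,\qquad \int\kappa(s)\,\partial_{\mathsf a_k^*,s}^*\Phi\,ds\rightharpoonup(i\xi_k-S_k)F\varphi, \tag{6.4}
$$
$$
\lambda^{-1}[K,\Phi]\rightharpoonup i\sum_l(\xi_l\bar S_l-\bar\xi_lS_l)F\varphi. \tag{6.5}
$$

*Proof.* Let $X=X_\xi$. Constants may depend on $\xi$.

**Step 1: commutators.** Conjugation by $X$ is the shift $X^*\mathsf a_kX=\mathsf a_k+i\lambda\xi_k$. It changes $\mathsf D_p$ by a combination of monomials with total coefficient $O(\lambda)$, uniformly in $p$. Let $J=i\sum_l(\xi_l\mathsf S_l^*-\bar\xi_l\mathsf S_l)$. From (5.4) and (4.1) we get
$$
\|X^*\mathsf V_kX-\mathsf V_k\|_\Gamma\le C\lambda\varepsilon^{-2},\qquad \|X^*KX-K-\lambda J\|_\Gamma\le C\lambda^2\varepsilon^{-2},
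$$
and likewise with $-\xi$ in place of $\xi$. Also $\|\mathsf V_k\|_\Gamma\le C\varepsilon^{-2}$ uniformly in $k$, while (5.5) gives $\|\mathsf S_k\|_\Gamma\le C_k$. Hence
$$
\|[\mathsf V_k,X]\|_\Gamma\le C\lambda\varepsilon^{-2},\qquad \|[K,X]\|_\Gamma\le C\lambda,\qquad \|\tau_sX-X\|_\Gamma\le C\lambda|s|. \tag{6.6}
$$
The last bound and (6.1) show that, for each $s$, the unitary $\tau_s$ on $L^2(\mu_0)$ converges strongly to the identity.

**Step 2: proof of (6.3).** We move the time evolution onto $X$. By (4.1) and (6.6),
$$
\|\Gamma^{1/4}[\tau_r\mathsf V_k,X]\Gamma^{1/4}\|_2=\|\Gamma^{1/4}[\mathsf V_k,\tau_{-r}X]\Gamma^{1/4}\|_2\le C\lambda\varepsilon^{-2}(1+|r|).
$$
By (4.4), $\partial_{B,s}\Phi=\lambda^{-1}\Gamma^{1/4}[\tau_sq(\mathrm{ad})B,X]\Gamma^{1/4}$, and $q(\mathrm{ad})$ is an integral of $\tau_r$ against a Schwartz function. Inserting (6.2) and $[\mathsf a_k,X]=i\lambda\xi_kX$, we obtain
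$$
\|\partial_{\mathsf a_k,s}\Phi-i\xi_ke^{-is\theta_k}q(\theta_k)\Phi\|\le C\lambda\varepsilon^{-2}(1+s^2).
$$
The case of $\mathsf a_k^*$ is the same. Since $|I|\lambda^2\varepsilon^{-4}\to0$, $q(0)=1$ and $\xi$ has finite support, (6.3) follows.

**Step 3: proof of (6.4).** Let $Y_\lambda=\Gamma^{1/4}X_\lambda\Gamma^{1/4}\to y$ strongly, with $X_\lambda$ uniformly bounded. We claim that $\mathsf S_kY_\lambda\rightharpoonup S_ky$. The sequence is bounded by (4.2). For a polynomial $P$, Lemmas 3.1 and 5.1 give $\mathsf S_k^*P\to\bar S_kP$, which identifies the weak limit. The same holds for $\mathsf S_k^*$ and for right multiplication.

We apply this to $Y_\lambda=\tau_{-s}\Phi$ and use that $\tau_s\to1$ strongly. This gives, for every $s$ and with uniform bounds,
$$
\tfrac12\{\tau_s\mathsf S_k,\Phi\}\rightharpoonup S_kF\varphi,\qquad \tfrac12\{\tau_s\mathsf S_k^*,\Phi\}\rightharpoonup\bar S_kF\varphi.
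$$
Write $\chi(-\omega)-\chi(\omega)=\frac\omega2\psi(\omega)$, where $\psi(\omega)=-2\int_{-1}^1\chi'(r\omega)\,dr$. This is the Fourier transform of a finite measure, and $\psi(0)=-4\chi'(0)=1$. From the definition of $\partial_{B,s}$,
$$
\partial_{B,s}^*\Phi=\partial_{B^*,s}\Phi+\tfrac12\big\{\tau_s\psi(\mathrm{ad})\,\lambda^{-1}[K,B^*],\,\Phi\big\}.
$$
Here $\lambda^{-1}[K,\mathsf a_k^*]=\mathsf S_k^*$ and $\lambda^{-1}[K,\mathsf a_k]=-\mathsf S_k$. So (6.4) follows from (6.3) and dominated convergence.

**Step 4: proof of (6.5).** By Step 1, $\lambda^{-1}[K,\Phi]$ is bounded and equals $\Gamma^{1/4}JX\Gamma^{1/4}+o(1)$. For any $\xi'$,
$$
\langle\Phi_{\xi'},\Gamma^{1/4}JX\Gamma^{1/4}\rangle=\langle J\Gamma^{1/2},X\Gamma^{1/2}X_{\xi'}^*\rangle.
$$
The first vector on the right converges weakly by Step 3, and the second converges strongly. This identifies the limit. ∎

### 6.3. Dominated initial states

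In this subsection $\sigma_\lambda\le M\Gamma$, and $Y_\lambda(t)$ is as in Lemma 4.1. Note that $\mathrm{Tr}[X_\xi P_t\sigma_\lambda]=\langle Y_\lambda(t),\Phi_\xi\rangle$.

**Step 1: compactness.** By (4.5) and Proposition 6.3, the functions $t\mapsto\langle Y_\lambda(t),\Phi_\xi\rangle$ are equicontinuous. Along a subsequence, therefore, $Y_\lambda(t_\lambda)\rightharpoonup f_t\varphi$ whenever $t_\lambda\to t<\infty$. The measures $\nu_t=f_t\mu$ form a weakly continuous curve of probability measures starting at $\nu_0$, and $0\le f_t\le M$ by Lemma 6.1.

The projections $\mathbb 1(\mathcal M\le n)$ have finite rank. Proposition 6.2 and the first bound in (4.5) thus give
$$
\int_0^{t}\|Y_\lambda(s)-f_s\varphi\|^2ds\to0\qquad\text{for all }t<\infty. \tag{6.7}
$$

**Step 2: identification.** We insert (6.3) in (4.5). The error is $o(1)\,\mathcal E(Y_\lambda)^{1/2}$, whose time integral over bounded intervals tends to $0$. Hence
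$$
\langle Y_\lambda(t)-Y_\lambda(0),\Phi_\xi\rangle=\int_0^t\langle Y_\lambda(s),\Xi_\lambda\rangle\,ds+o(1),
$$
where
$$
\Xi_\lambda=\frac{i\alpha}\lambda[K,\Phi_\xi]-\gamma\sum_k\int\kappa(s)\big(i\xi_k\partial_{\mathsf a_k,s}^*-i\bar\xi_k\partial_{\mathsf a_k^*,s}^*\big)\Phi_\xi\,ds.
$$
By (6.4) and (6.5), $\Xi_\lambda$ converges weakly to
$$
\sum_k\Big(\alpha(\bar\xi_kS_k-\xi_k\bar S_k)-2\gamma|\xi_k|^2-i\gamma(\bar\xi_kS_k+\xi_k\bar S_k)\Big)F_\xi\varphi=(\mathcal LF_\xi)\varphi.
$$
Together with (6.7), this shows that $\nu_t$ solves (3.2). By Proposition 3.2, $\nu_t$ is the law of $u(t)$. The limit being unique, the whole family converges. This proves (2.4) on bounded time intervals.

**Step 3: strong convergence at positive times.** The evolution is a contraction, so for $t\ge t_0$ and $a>0$,
$$
\|Y_\lambda(t+a)-Y_\lambda(t)\|^2\le\frac1{t_0}\int_0^{t_0}\|Y_\lambda(s+a)-Y_\lambda(s)\|^2ds.
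$$
By (6.7), the right side tends to $0$ as $a\to0$ and $\lambda\to0$. Thus $Y_\lambda(t)$ is close to its short time averages, which converge strongly. It follows that $Y_\lambda(t)\to f_t\varphi$ in norm, locally uniformly on $(0,\infty)$, and that the limit is continuous there. Lemma 6.1, applied to $Y_\lambda(t)-\Gamma^{1/4}\mathrm{Op}(G)\Gamma^{1/4}$, gives (2.5) on compact subsets of $(0,\infty)$.

**Step 4: long times.** Let $\lambda_n\to0$ and $t_n\to\infty$. By (4.5) there are times $s_n\le t_n$ with $\mathcal E(Y_{\lambda_n}(s_n))\to0$. By Proposition 6.2, a subsequence of $Y_{\lambda_n}(s_n)$ converges strongly to some $f\varphi$, with $0\le f\le M$ and $\int f\,d\mu=1$. From (6.4) we obtain
$$
\int f\,(\bar S_k-i\bar\xi_k)F_\xi\,d\mu=0\qquad\text{for all }k,\xi.
$$
Fix $k$. By uniqueness of Fourier transforms, this identity holds for the conditional law of $u_k$ given the other modes, almost surely. That law has a smooth positive density proportional to $e^{-h_k|u_k|^2-W}$, because $W$ is a polynomial in $u_k,\bar u_k$. The identity then says that $\partial f/\partial u_k=0$ in the sense of distributions.

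As $f$ is real, it does not depend on $u_k$. Kolmogorov's zero–one law for the product measure $\mu_0$ gives $f=1$. Since $\Gamma^{1/2}$ is stationary,
$$
\|P_{t_n}\sigma_{\lambda_n}-\Gamma\|_1\le\|Y_{\lambda_n}(t_n)-\Gamma^{1/2}\|_2\le\|Y_{\lambda_n}(s_n)-\Gamma^{1/2}\|_2\to0.
$$
This is (2.6). Combined with Step 3 for $G=1$, it shows that $f_t\to1$ in $L^1(\mu)$ as $t\to\infty$. So (2.4) and (2.5) hold uniformly up to $t=\infty$.

### 6.4. General initial states

To pass to the entropy condition (2.3) we use a version of the substate theorem [21], with the construction of [10].

**Lemma 6.4 (Approximation by dominated states).**
*Let $\mathrm{Tr}[\sigma(\log\sigma-\log\Gamma)]\le C_0$. For $M$ large, depending only on $C_0$, there is a state $\sigma^M\le2M\Gamma$ with $\|\sigma-\sigma^M\|_1\le C\sqrt{(C_0+1)/\log M}$.*

*Proof.* Let $\Delta=(\sigma-M\Gamma)_+$ and let $P$ be the projection on its support. Then $\mathrm{Tr}[P\Gamma]\le1/M$. Monotonicity of relative entropy under the measurement $\{P,1-P\}$ gives
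$$
\mathrm{Tr}\,\Delta\le\mathrm{Tr}[P\sigma]\le(C_0+1)/\log M.
$$
We have $\sigma\le M\Gamma+\Delta$. The contraction $U=(M\Gamma)^{1/2}(M\Gamma+\Delta)^{-1/2}$ therefore satisfies $U\sigma U^*\le M\Gamma$, and
$$
\|(1-U)\sigma^{1/2}\|_2^2\le\mathrm{Tr}\big[(M\Gamma+\Delta)(2-U-U^*)\big]\le2\,\mathrm{Tr}\,\Delta,
$$
by operator monotonicity of the square root. We take for $\sigma^M$ the normalization of $U\sigma U^*$. ∎

*End of the proof of Theorem 2.1.* From any sequence $\lambda\to0$ we extract a subsequence along which, for each large integer $M$, the states $\sigma_\lambda^M$ have a de Finetti measure $\nu_0^M\le2M\mu$. This is possible by weak compactness and Lemma 6.1. Testing with $\mathrm{Op}(G)$, $|G|\le1$, shows that $\nu_0^M\to\nu_0$ in total variation. In particular $\nu_0\ll\mu$.

The quantum evolution contracts the trace norm and the classical one contracts total variation. The conclusions of Section 6.3 for $\sigma_\lambda^M$ therefore pass to $\sigma_\lambda$ as $M\to\infty$, uniformly in time. ∎

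*Proof of Corollary 2.2.* For trace-class operators $\sigma_\lambda$ and $f\in L^1(\mu)$, write $\sigma_\lambda\rightsquigarrow f$ if, for every $a>0$, there is a trigonometric polynomial $G$ with
$$
\|f-G\|_{L^1(\mu)}\le a,\qquad \limsup_{\lambda\to0}\|\sigma_\lambda-\Gamma^{1/2}\mathrm{Op}(G)\Gamma^{1/2}\|_1\le a.
$$
This implies $\mathrm{Tr}\,\sigma_\lambda\to\int f\,d\mu$. By (6.1) it also implies $X_\xi\sigma_\lambda\rightsquigarrow F_\xi f$.

Each $\Gamma^{1/2}\mathrm{Op}(G)\Gamma^{1/2}$ is a linear combination, with converging coefficients, of dominated states that have de Finetti measures. By (2.5) and contractivity, $\sigma_\lambda\rightsquigarrow f$ therefore implies $P_t\sigma_\lambda\rightsquigarrow\mathsf T_tf$ for $t>0$, where $\mathsf T_t$ is the linear evolution of densities under (2.2). We start from $P_{t_1}\sigma_\lambda\rightsquigarrow f_{t_1}$, iterate these two rules, and conclude by the Markov property of $u$. ∎
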